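\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\bC{\mathbf C}
\def\cH{\mathcal H}
\def\re{\operatorname{Re}}
\def\dv{\operatorname{div}}

\title{Super-indicial roots and minimal hypersurfaces with prescribed rates of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A minimal submanifold asymptotic to a cone with smooth link converges to it either like a power of the radius $r$, or like one of finitely many powers of $\log r$. We show that at infinity this restriction fails completely for the cylinder over the Clifford cone in $\R^5$. We construct entire minimal hypersurfaces, smooth and embedded outside a discrete set, whose density ratio converges at a rate that is prescribed up to an absolute constant. The rate can be any negative power of $\log r$, it can be faster than all such powers without being a power of $r$, and it can be slower than any given function.
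\end{abstract}

\section{Introduction}
\subsection{The result}
Suppose a minimal submanifold has, at a point or at infinity, a tangent cone of multiplicity one with smooth link. Put $\tau=|\log r|$. The cone is then unique \cite{Simon83}. The convergence is exponential in $\tau$ when the cone is integrable \cite{AA}, and it may be only a negative power of $\tau$ otherwise \cite{AS}. Wang \cite{Wang} built a Fredholm theory at indicial weights and deduced a gap: at an isolated singularity, convergence at the rate $\delta_0/\tau$, with $\delta_0$ small, improves to exponential convergence. Choi and Hung \cite{CH} then proved that every non-exponential rate is $\tau^{-\alpha}$, where $\alpha\le1$ belongs to a finite set of rational numbers determined by the cone.

The theory in \cite{Wang} excludes the weights called there \emph{super-indicial}, which come from complex or double indicial roots. When the link is smooth, such roots only affect exponentially decaying terms. We show that they govern the convergence when they belong to a singularity of the link. The gap, the finiteness of the set of rates, and the existence of any rate at all are then lost, already in codimension one.

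\begin{Def}\label{def:cone}
Write $X=(x,y)=(x_1,x_2,y)\in\R^2\times\R^2\times\R$, and let
\[
\bC=\{|x_1|=|x_2|\}\subset\R^5 .
\]
This is the product of the $y$-axis with the cone over the Clifford torus. Its density is $\pi/2$. The density ratio of a $4$-varifold $V$ is $\theta(r)=\|V\|(B_r)/(\frac{\pi^2}{2}r^4)$, and its \emph{deficit} is
\[
D(\tau)=\frac\pi2-\theta(e^\tau).
\]
\end{Def}

The relevant indicial roots of the Clifford cone are $-\frac32\pm i\beta$, where $\beta=\sqrt7/2$. Throughout, $\kappa=3\pi/\beta$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $f$ be a nondecreasing $C^1$ function on a half-line, with $f\to\infty$ and $f^2f'\to0$ as $\tau\to\infty$. Then there is a closed set $M\subset\R^5$ such that:
\begin{itemize}
\item[(i)] $M$ is a smooth embedded minimal hypersurface outside a discrete subset of the $y$-axis, and it is stationary in $\R^5$ with multiplicity one;
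\item[(ii)] $r^{-1}M$ converges to $\bC$, with multiplicity one, as $r\to\infty$;
\item[(iii)] $C^{-1}e^{-f(\tau)}\le D(\tau)\le Ce^{-f(\tau)}$ for all large $\tau$.
\end{itemize}
\end{thm}

\begin{rmk}
The deficit can therefore be comparable to $(\log r)^{-\alpha}$ for any real $\alpha>0$, to $\exp(-(\log r)^\sigma)$ for any $0<\sigma<1/3$, or to $1/\log\log r$. Products with Euclidean spaces give hypersurfaces with the same rates in every $\R^n$, $n\ge5$.
\end{rmk}

\begin{rmk}
Earlier work on hypercones times Euclidean spaces mostly concerns stable cones. It includes the uniqueness theorems \cite{Simon94,Sz}, and an entire hypersurface asymptotic to the cylinder over the Simons cone \cite{HS}. Colding and Minicozzi obtain a rate for the density at infinity when the submanifold is suitably confined; see \cite{CM}. Hsiang \cite{Hsiang} found smooth minimal hypersurfaces of $S^4$ which accumulate on the link of $\bC$, using the complex roots above. His examples are distinct cones. Here a single hypersurface passes through an infinite sequence of density levels, at times which we choose.
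\end{rmk}

\begin{rmk}
We do not know whether $M$ can be chosen without singular points. We prove nothing about rates at a finite point: the construction uses that the density ratio is \emph{below} its limit. The restriction $\sigma<1/3$ comes from a logarithmic loss in Proposition~\ref{prop:quant}, and we do not claim it is sharp.
\end{rmk}

\subsection{Simple consequences}
\begin{cor}\label{cor:slow}
For every function $\varphi$ with $\varphi(\tau)\to0$ as $\tau\to\infty$, there is a hypersurface satisfying (i) and (ii) with $D(\tau)\ge\varphi(\tau)$ for all large $\tau$.
\end{cor}

The gap in \cite{Wang} is stated for the function whose graph is the submanifold. In those terms we have the following.

\begin{cor}\label{cor:graph}
Let $M$ be the hypersurface constructed in Theorem~\ref{thm:main}. Let $A$ be a compact rotationally invariant subset of $\bC$ that avoids the $y$-axis and contains a neighbourhood in $\bC$ of $\bC\cap\{y=0,\ |X|=1\}$. Let $E(\tau)$ be the supremum, over $\tau'\ge\tau$, of the $C^0(A)$ norm of the graph function of $e^{-\tau'}M$. Then for large $\tau$,
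\[
C^{-1}e^{-f(\tau)/2}\le E(\tau)\le C_A\,f(\tau)e^{-f(\tau)/2}.
\]
In particular, for $f=4\log\tau$ the convergence is $o(1/\tau)$ but is not exponential.
\end{cor}

The proof has three parts. First, near $\bC$ the deficit of a symmetric hypersurface can stay almost constant only near the values $d_0e^{-\kappa j}$, $j\in\mathbb Z$. Second, it drops by a definite factor whenever the hypersurface meets a certain ray of $\bC$. Third, a Borsuk--Ulam argument forces $K$ such meetings at prescribed radii, while keeping the deficit above $ce^{-\kappa K}$. The same $\kappa$ appears in the first and third parts. Hence the meetings use up all but boundedly many of the available levels, and this determines the deficit at every radius.

Forcing an orbit through prescribed cycles is the idea behind the cup-length arguments of Hofer \cite{Hofer}. The use of the odd symmetry of the Allen--Cahn equation follows Gaspar and Guaraco \cite{GG}.

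\medskip\noindent\textbf{Organization of the paper.} Section~\ref{sec:prep} sets up the class of varifolds. Section~\ref{sec:local} proves the two local estimates. Section~\ref{sec:exist} contains the existence argument and the proof of Theorem~\ref{thm:main}. The corollaries are proved in Section~\ref{sec:appl}. Two elementary lemmas are deferred to the Appendix.

\section{Preparation}\label{sec:prep}
Let $G=O(2)\times O(2)\times\mathbb Z_2$, where the last factor acts by $y\mapsto-y$. Off the axis $\{x=0\}$ we use the invariant coordinates $(\tau,t,v)$ defined by
\[
|X|=e^\tau,\qquad y=-e^\tau\tanh t,\qquad |x_1|^2-|x_2|^2=|x|^2\sin2v,\qquad |v|\le\pi/4 .
\]
Put $s=s(t)=\operatorname{sech}t=|x|/|X|$. Then $\bC=\{v=0\}$. The area of an invariant graph $v=v(\tau,t)$ is
\begin{equation}\label{eq:area}
2\pi^2\int e^{4\tau}s^3\cos2v\;N\,dt\,d\tau,\qquad N=\sqrt{1+v_t^2+s^2v_\tau^2},
\end{equation}
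and $|X^\perp|=e^\tau s|v_\tau|/N$ on this graph. A $G$-invariant cone has density $2\ell$, where
\begin{equation}\label{eq:len}
\ell=\int_{t\le0}s^3\cos2v\,\sqrt{dt^2+dv^2}
\end{equation}
is the weighted length of half of its profile curve. For $\bC$ we have $\ell=\pi/4$. Minimal cones correspond to geodesics of this length. For graphs the geodesic equation is
\begin{equation}\label{eq:geod}
v''=(1+v'^2)(3v'\tanh t-2\tan2v).
\end{equation}
Fix a unit vector $q\in\bC$ with $x_1=x_2$ and $y=0$.

\begin{Def}\label{def:adm}
A stationary integral $4$-varifold $V$ in $B_R\subset\R^5$, $0<R\le\infty$, is \emph{admissible} if it is $G$-invariant, $\theta\le\pi/2$, and in $B_{R/20}$ it is the reduced boundary, with multiplicity one, of a $G$-invariant set.

We only consider times $\tau\le\log R-5$. Let $V_\tau$ be the restriction of $e^{-\tau}V$ to $\{e^{-2}<|X|<e^2\}$. A time $\tau$ is \emph{marked} if $e^\tau q\in\operatorname{spt}V$.
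\end{Def}

By the monotonicity formula, $D$ is continuous, nonnegative and nonincreasing, and
\begin{equation}\label{eq:mono}
\delta(\tau):=D(\tau-2)-D(\tau+2)=\frac2{\pi^2}\int_{e^{\tau-2}<|X|<e^{\tau+2}}\frac{|X^\perp|^2}{|X|^6}\,d\|V\| .
\end{equation}
Also, all density ratios of balls in $B_R$ centred in $B_{R/20}$ are at most $\frac\pi2(\frac{20}{19})^4<1.93$.

By Allard's compactness theorem \cite{Allard} and White's theorem \cite{White}, a varifold limit of stationary reduced boundaries is a reduced boundary plus twice an integral varifold. The bound $1.93$ removes the second term. Thus every limit of rescalings of admissible varifolds about points of $B_{R/20}$ is a stationary reduced boundary with density ratios at most $1.93$. We call these \emph{limit boundaries}. Limits of admissible varifolds are admissible. By Allard's regularity theorem, convergence to a limit boundary is smooth near its regular points.

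\begin{lem}\label{lem:plane}
A nonzero conical limit boundary that is invariant under the translations of a $2$-plane is a hyperplane. Consequently, an $O(2)\times O(2)$-invariant limit boundary that is a cone, or is invariant under $y$-translations, is smooth off the axis.
\end{lem}
\begin{proof}
The cross-section is the cone over a geodesic net in $S^2$. Each vertex has even order because the net is a boundary, and order less than four by the density bound. So the net is a single great circle. In the second statement, a tangent cone at a point off the axis is invariant in a direction of rotation, and also in the radial or the $y$-direction.
\end{proof}

Let $S_+\subset\R^4$ be the smooth $O(2)\times O(2)$-invariant minimal hypersurface through the circle $\{|x_1|=1,\ x_2=0\}$. Let $S_-$ be its image under the swap of $x_1$ and $x_2$. These hypersurfaces are asymptotic to the Clifford cone \cite{Alencar}. For large $T=\log|x|$, the hypersurface $S_+$ is a graph $v=v_S(T)$, and $v_S$ solves \eqref{eq:geod} with $\tanh t$ replaced by $-1$. The linearization $v''+3v'+4v=0$ has roots $-\frac32\pm i\beta$, and the nonlinearity is cubic. Therefore, in the $C^1$ sense,
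\begin{equation}\label{eq:S}
v_S(T)=\re\big(A_Se^{(-3/2+i\beta)T}\big)+O(e^{-9T/2}),\qquad A_S\ne0 .
\end{equation}

\begin{lem}\label{lem:class}
(a) An admissible cone that contains $q$ is $\bC$.

(b) A nonzero limit boundary that is invariant under $O(2)\times O(2)$ and under $y$-translations is $\bC$, or $\lambda S_\pm\times\R$ for some $\lambda>0$.
\end{lem}
\begin{proof}
(a) By Lemma~\ref{lem:plane} the profile is a smooth geodesic near $q$, and it is symmetric under $y\mapsto-y$. So it lies in $\{y=0\}$ or is orthogonal to it. The first case is impossible for the boundary of a set that is even in $y$. In the second case the geodesic is $\{v=0\}$, which already has density $\pi/2$.

(b) The Clifford torus is the only minimal principal orbit in $S^3$. So the tangent cone at infinity of the cross-section is the Clifford cone, with multiplicity one by the density bound. There are no compact components, so the profile is a single arc with one unbounded end. If the other end lies on $\{x_1=0\}$ or $\{x_2=0\}$ away from the origin, the cross-section is $\lambda S_\pm$. Otherwise the origin is in the support. Its density is then $\pi/2$, so the cross-section is the Clifford cone by monotonicity.
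\end{proof}

\noindent\textbf{Constants.} The letters $c$ and $C$ denote absolute positive constants, which may change from line to line. We write $a\asymp b$ for $C^{-1}b\le a\le Cb$.

\section{The local estimates}\label{sec:local}
Fix a small absolute constant $\eta_0>0$. Call $t\le0$ \emph{flat} if the part of $V$ in the box
\[
Q_t=\{(\tau,t',v):\ |t'-t|<1,\ |\tau|<s(t)/2\}
\]
is a graph $v=v(\tau,t')$ with $s(t)^a|\partial_\tau^a\partial_{t'}^bv|\le\eta_0$ for $a+b\le3$.

\begin{lem}\label{lem:graph}
Suppose $t$ is flat and $\int_{Q_t}|X^\perp|^2d\|V\|\le C\delta s(t)$ for a number $\delta\ge0$. Then at $(0,t)$,
\begin{gather}
s|v_\tau|+s|v_{\tau t}|+s^2|v_{\tau\tau}|\le C\delta^{1/2}s^{-3/2},\label{eq:vtau}\\
s^{-3}(s^3v_t)_t+4v=F,\qquad |F|\le C\big(|v|^3+|v_t|^3+\delta^{1/2}s^{-3/2}\big).\label{eq:ode}
\end{gather}
\end{lem}
\begin{proof}
The function $X\cdot\nu$ is a Jacobi field. The hypersurface has curvature at most $C/s$ in the box, and area comparable to $s^4$. Interior estimates give $s^a|\nabla^a(X\cdot\nu)|\le C\delta^{1/2}s^{-3/2}$ for $a=0,1$, which implies \eqref{eq:vtau}. The Euler--Lagrange equation of \eqref{eq:area} differs from \eqref{eq:geod} by terms bounded by a multiple of the left side of \eqref{eq:vtau}. This gives \eqref{eq:ode}.
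\end{proof}

\subsection{The drop at a marked time}
\begin{prop}\label{prop:jump}
There is $c_0>0$ such that $D(\tau-2)\ge(1+c_0)D(\tau+2)$ whenever $V$ is admissible and $\tau$ is marked.
\end{prop}
\begin{proof}
Take $\tau=0$ and $\delta=\delta(0)$. We must show $D(2)\le C\delta$. Since $D\le\pi/2$, we may assume that $\delta$ is small. By compactness and Lemma~\ref{lem:class}(a), $V_0$ is then close to $\bC$. Apply \eqref{eq:vtau} at $t=0$ to the rescalings of $V$. As $v(0,0)=0$, we get
\begin{equation}\label{eq:eq}
|v(\tau,0)|\le C\delta^{1/2}\qquad\text{for }|\tau|\le1 .
\end{equation}

Let $\psi\in[0,\pi/2]$ be the angle to the positive $y$-axis, and put
\[
g(\psi)=\frac1{\sin^{2}\psi}\int_0^\psi\sin^2u\,du,\qquad b=1-3g\cot\psi .
\]
Then $g'+2g\cot\psi=1$ and $g(\pi/2)=\pi/4$. We have $b>0$ for $\psi>0$, because $\sin^3\psi=3\int_0^\psi\sin^2u\cos u\,du$. Near $0$, $g\sim\psi/3$ and $b\sim\psi^2/5$. So $g^2\le Cb$.

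Let $\zeta=\chi^2$, where $\chi\in C_c^\infty(-1,1)$ is fixed and nonzero. On $\{y\ge0\}$ consider the field $Y=\zeta(\tau)e^{-3\tau}g(\psi)e_\psi$, where $e_\psi$ is the unit vector in the direction of increasing $\psi$. Write $\nu_r$ and $\nu_\psi$ for the components of the unit normal along $X/|X|$ and $e_\psi$. Then
\begin{align*}
\dv_VY&=e^{-4\tau}\Big[\zeta\big(1-b\nu_\psi^2+g\cot\psi\,\nu_r^2\big)-(\zeta'-4\zeta)g\,\nu_r\nu_\psi\Big]\\
&\le e^{-4\tau}\big[\zeta+C\nu_r^2\,1_{|\tau|<1}\big],
\end{align*}
since the cross term is absorbed by $\zeta b\nu_\psi^2$. On the support of $Y$, the hypersurface meets $\{y=0\}$ orthogonally along the graph $v(\tau,0)$. The first variation formula on $\{y>0\}$ and \eqref{eq:mono} give
\[
\int_{y>0}\zeta e^{-4\tau}d\|V\|\ \ge\ \frac\pi4\cdot2\pi^2\int\zeta\cos2v(\tau,0)\,d\tau-C\delta .
\]
The left side equals $\pi^2\int\zeta\,\theta(e^\tau)\,d\tau+O(\delta)$. By \eqref{eq:eq} we obtain $\int\zeta D\,d\tau\le C\delta$, and hence $D(2)\le C\delta$.
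\end{proof}

\subsection{Quantization of the deficit}
Let $\phi$ be the complex solution of $s^{-3}(s^3\phi')'+4\phi=0$ with $\phi=s^{-3/2+i\beta}(1+O(s^2))$ as $t\to-\infty$. The Wronskian of $\re\phi$ and $\operatorname{Im}\phi$ is a nonzero multiple of $s^{-3}$. In particular $\phi'(0)\ne0$. Choose $\epsilon_0>0$ with $\re\big(A_S\epsilon_0^{-i\beta}\phi'(0)\big)=0$, and set
\[
d_0=\tfrac13\beta^2|A_S|^2\epsilon_0^3 .
\]

\begin{prop}\label{prop:quant}
Consider a sequence of admissible varifolds with $V_0\to\bC$. Write $D=D(0)$ and $\delta=\delta(0)$. Assume that either
\begin{itemize}
\item[(a)] $D>0$ and $\delta\log^2D=o(D)$, or
\item[(b)] the varifolds are cones different from $\bC$.
\end{itemize}
Then eventually $D>0$ and $|v(0,0)|\asymp D^{1/2}$. Moreover there are integers $j$ such that $D=(1+o(1))\,d_0e^{-\kappa j}$.
\end{prop}
\begin{proof}
It suffices to prove this along a subsequence. Note that $D\to0$ and $\delta\to0$. In case (a) we have
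\begin{equation}\label{eq:small}
\delta\log^2\delta=o(D).
\end{equation}
Expressions of this form are read as $0$ when $\delta=0$.

\emph{Step 1: a good sphere.} By the weak $(1,1)$ maximal inequality for the measure $-dD$, there is $\tau_0\in[-1,1]$ with
\[
D(\tau_0-r)-D(\tau_0+r)\le C\delta r\qquad\text{for }0<r\le1 .
\]
Rescale so that $\tau_0=0$. This changes $D$ by at most $\delta$, and it changes $v(0,0)$ by at most $C\delta^{1/2}$, by \eqref{eq:vtau}. Neither change affects the conclusion. Now Lemma~\ref{lem:graph} applies at every flat $t$. With $P=(0,0,1)$ we also have
\begin{equation}\label{eq:max}
\int_{B_r(P)}|X^\perp|^2d\|V\|\le C\delta r\qquad\text{for }r\le1/2 .
\end{equation}

Put $h=(\delta|\log\delta|)^{1/3}$. Let $t_*$ be the infimum of those $t$ for which $s(t)\ge h$ and all of $[t,0]$ is flat. Since $V_0\to\bC$, we have $s(t_*)\to0$.

\emph{Step 2: the ODE.} On the unit sphere write $v=\re(A\phi)$ and $v_t=\re(A\phi')$, with $A=A(t)\in\mathbb C$. Variation of constants in \eqref{eq:ode} gives
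\[
|A'|\le Cs^{3/2}|F|\le C\big(|A|^3s^{-3}+\delta^{1/2}\big).
\]
Take a finite $t_1\in[t_*,-1]$, and put $s_1=s(t_1)$, $L=|\log s_1|$ and $a=|A(t_1)|$. Then $a\le C\eta_0s_1^{3/2}$ and $\delta=o(s_1^3)$. We claim that for $t_1\le t\le0$,
\begin{equation}\label{eq:A}
|A(t)-A(t_1)|\le Ca^3s_1^{-3}+C(1+t-t_1)\delta^{1/2}.
\end{equation}
Indeed, as long as $|A|\le2a+C'(1+t-t_1)\delta^{1/2}$, we have
\[
\int_{t_1}^t|A|^3s^{-3}\le C\big(a^3+C'^3\delta^{3/2}\big)s_1^{-3}\le Ca^3s_1^{-3}+\delta^{1/2}.
\]
This gives \eqref{eq:A}. For $\eta_0$ small and $C'$ large it improves the assumed bound, so that bound persists.

\emph{Step 3: the density ratio.} Let
\[
I=\int_{t_1}^0s^3\Big(\cos2v\sqrt{1+v_t^2}-1\Big)dt=\frac12\int_{t_1}^0s^3(v_t^2-4v^2)\,dt+O\Big(\int_{t_1}^0|A|^4s^{-3}dt\Big).
\]
Integrate by parts, and use \eqref{eq:ode}, \eqref{eq:A} and $v_t(0,0)=0$. This yields
\begin{equation}\label{eq:I}
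I=-\tfrac12s_1^3\,(vv_t)(0,t_1)+O\big(a^4s_1^{-3}+aL\delta^{1/2}+L^2\delta\big).
\end{equation}

For almost every $r$, the first variation formula gives $\theta(r)=(2\pi^2r^4)^{-1}\int_{\operatorname{spt}V\cap\partial B_r}|X^\top|\,d\cH^3$. On the unit sphere, $1-|X^\top|\le C\delta s^{-3}$ for $t\ge t_1$, by \eqref{eq:vtau}. Let $r\to1$ and discard the part $|t|>|t_1|$. We get
\[
\tfrac12D\le\int_{-\infty}^{t_1}s^3dt-I+CL\delta ,
\]
and therefore
\begin{equation}\label{eq:Dup}
D\le C\big(s_1^3+L^2\delta\big).
\end{equation}

\emph{Step 4: the inner region.} We claim that
\begin{equation}\label{eq:core}
s(t_*)>h\qquad\text{and}\qquad\delta\log^2s(t_*)=o\big(s(t_*)^3\big).
\end{equation}
In case (a), let $t_1\downarrow t_*$ in \eqref{eq:Dup} and note that $L^2\delta\le\delta\log^2\delta$. By \eqref{eq:small} we obtain $s(t_*)^3\ge cD$, and \eqref{eq:core} follows. In case (b) we have $\delta=h=0$. If $t_*=-\infty$, then letting $t_1\to-\infty$ in \eqref{eq:A} gives $A\equiv0$, so $V=\bC$. This is excluded, so \eqref{eq:core} holds here too.

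Rescale about $P$ by the factor $s(t_*)^{-1}$ and pass to a limit boundary. By \eqref{eq:max} and \eqref{eq:core}, the vector $\partial_y$ is tangent to the limit, so the limit is invariant under $y$-translations. It is nonzero, because every $t>t_*$ is flat. It is not $\bC$, because otherwise Allard's theorem would make a neighbourhood of $t_*$ flat. By Lemma~\ref{lem:class}(b) the limit is $\lambda S_\pm\times\R$. Set $\epsilon=\lambda s(t_*)$. Then $\epsilon^{-1}(V-P)\to S_\pm\times\R$ smoothly on compact sets.

\emph{Step 5: matching.} Fix a large $T$, and choose $t_1$ with $s_1=e^T\epsilon$. Below, $o_T(1)$ denotes a quantity whose $\limsup$ in absolute value along the sequence tends to $0$ as $T\to\infty$. By \eqref{eq:S}, \eqref{eq:A} and \eqref{eq:core},
\begin{equation}\label{eq:Amatch}
A(t)=\pm A_S\,\epsilon^{3/2-i\beta}\,(1+o_T(1))\qquad\text{for }t_1\le t\le0 .
\end{equation}
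The condition $v_t(0,0)=0$ reads $\re(A(0)\phi'(0))=0$. As $A(0)$ does not depend on $T$, we conclude that
\begin{equation}\label{eq:eps}
\epsilon=(1+o(1))\,\epsilon_0e^{-\pi j/\beta}\quad\text{for some }j\in\mathbb Z,\qquad |v(0,0)|\asymp\epsilon^{3/2}.
\end{equation}

By Step 4, $V$ is smooth near the unit sphere and transverse to it. So the formula for $\theta(r)$ in Step 3 holds at $r=1$. The part $t\le t_1$ contributes $\epsilon^3(\ell_S+o(1))$ to $\frac12\theta(1)$. Here $\ell_S$ is the length of the profile of $S_+\cap B_{e^T}$ with the weight $|x|^2\cos2v$. The first variation formula on $S_+$ gives
\[
3\ell_S=e^{3T}\,\frac{\cos2v_S(T)}{\sqrt{1+v_S'(T)^2}} .
\]
Combine this with \eqref{eq:I}, \eqref{eq:core} and \eqref{eq:S}. With $v_S$ and $v_S'$ evaluated at $T$,
\begin{align*}
\frac D{2\epsilon^3}&=\tfrac13e^{3T}-\ell_S+\tfrac12e^{3T}v_Sv_S'+o_T(1)\\
&=\tfrac16e^{3T}\big((v_S'+\tfrac32v_S)^2+\beta^2v_S^2\big)+o_T(1)=\tfrac16\beta^2|A_S|^2+o_T(1).
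\end{align*}
Thus $D=(\frac13\beta^2|A_S|^2+o(1))\epsilon^3$. The proposition now follows from \eqref{eq:eps}.
\end{proof}

\subsection{The time spent between two levels}
Fix a metric $\mathbf d$ for varifold convergence on the annulus in Definition~\ref{def:adm}.

\begin{lem}\label{lem:close}
For every $\varepsilon>0$ there is $D_0>0$ with the following property. If $V$ is admissible, $D(\tau-2)\le D_0$, and some $\tau'\ge\tau$ is marked, then $\mathbf d(V_\tau,\bC)\le\varepsilon$.
\end{lem}
\begin{proof}
Let $\mathcal K$ be the compact set of admissible cones of density $\pi/2$. By Proposition~\ref{prop:quant}(b), $\bC$ is isolated in $\mathcal K$. Since $0\le D\le D_0$ after the time $\tau-2$, compactness shows that $V_{\tau''}$ is as close to $\mathcal K$ as we like for all $\tau''\in[\tau,\tau']$, once $D_0$ is small. By Lemma~\ref{lem:class}(a), $V_{\tau'}$ is close to $\bC$. Finally, $V_{\tau''}$ depends continuously on $\tau''$.
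\end{proof}

When $D>0$, define the nondecreasing function $J(\tau)$ by $D=d_0e^{-\kappa J}$. By Proposition~\ref{prop:jump} we can fix $\eta\in(0,1/10)$ such that
\begin{equation}\label{eq:jumpJ}
J(\tau+2)\ge J(\tau-2)+4\eta\qquad\text{whenever $\tau$ is marked.}
\end{equation}

\begin{cor}\label{cor:time}
There are absolute constants $n_0\in\mathbb N$ and $C_1$ with the following property. Let $V$ be admissible, and let $\mathcal I$ be an interval to the left of a marked time. If $n\ge n_0$ is an integer and $n+\eta\le J\le n+1-\eta$ on $\mathcal I$, then $|\mathcal I|\le C_1n^2$.
\end{cor}
\begin{proof}
Let $[\tau-2,\tau+2]\subset\mathcal I$. We claim that $\delta(\tau)\ge cD(\tau)/n^2$ if $n_0$ is large. Otherwise there is a sequence with $n\to\infty$ and $n^2\delta(\tau)/D(\tau)\to0$. By Lemma~\ref{lem:close} we have $V_\tau\to\bC$. Proposition~\ref{prop:quant}(a) then gives $\operatorname{dist}(J(\tau),\mathbb Z)\to0$, a contradiction. So $J$ increases by at least $c/n^2$ on each subinterval of $\mathcal I$ of length $4$.
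\end{proof}

\section{Existence and proof of Theorem \ref{thm:main}}\label{sec:exist}
\begin{prop}\label{prop:exist}
Let $\tau_1<\dots<\tau_K$ and $R=e^{\tau_K+5}$. There is an admissible varifold in $B_R$ for which every $\tau_k$ is marked and $D\ge ce^{-\kappa K}$.
\end{prop}
\begin{proof}
Let $v_\xi$, $\xi\in S^K$, be the functions of Lemma~\ref{lem:sweep}, extended evenly in $t$. Let $\Sigma_\xi\subset S^4$ be the boundary of the region $\{v>v_\xi(t)\}$. By \eqref{eq:len},
\begin{equation}\label{eq:Sigma}
\cH^3(\Sigma_\xi)\le2\pi^2\big(\tfrac\pi2-ce^{-\kappa K}\big).
\end{equation}

For $\varepsilon>0$ consider the problem
\begin{equation}\label{eq:AC}
\varepsilon^2\Delta u=u^3-u\ \text{ in }B_R,\qquad u=g_\xi\ \text{ on }\partial B_R ,
\end{equation}
with energy density $e_\varepsilon(u)=\frac\varepsilon2|\nabla u|^2+\frac1{4\varepsilon}(1-u^2)^2$. Here $g_\xi$ is $\tanh(d_\xi/\sqrt2\varepsilon)$, where $d_\xi$ is the signed distance in $\partial B_R$ to $R\Sigma_\xi$. We smooth $g_\xi$ by the heat flow of the sphere, for a time so short that its energy changes by at most $\varepsilon$. With $\sigma_0=2\sqrt2/3$, the co-area formula gives
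\begin{equation}\label{eq:bdry}
\limsup_{\varepsilon\to0}\ \max_\xi\int_{\partial B_R}e_\varepsilon(g_\xi)\le\sigma_0R^3\max_\xi\cH^3(\Sigma_\xi).
\end{equation}

Let $\mathcal E$ be the Banach space of $G$-invariant continuous functions on $\overline B_R$. Define an involution by $(\iota u)(x_1,x_2,y)=-u(x_2,x_1,y)$. Then $g_{-\xi}=\iota g_\xi$. Let $w$ be a bounded odd Lipschitz function that equals $u^3-u$ on $[-1,1]$ and is positive on $(1,\infty)$. Let $\mathcal T(u,\xi)$ be the solution $u'$ of $\varepsilon^2\Delta u'=w(u)$ with boundary values $g_\xi$. The map $\mathcal T$ is continuous and equivariant, and its range is relatively compact. Its fixed points satisfy $|u|\le1$ by the maximum principle, so they solve \eqref{eq:AC}.

The numbers $u(e^{\tau_k}q)$ change sign under $\iota$. By Lemma~\ref{lem:BU} there are $\xi$ and a $G$-invariant solution $u_\varepsilon$ of \eqref{eq:AC} with
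\[
u_\varepsilon(e^{\tau_k}q)=0\qquad\text{for }k=1,\dots,K .
\]
The Pohozaev identity gives
\begin{equation}\label{eq:poh}
\int_{B_R}\big(5e_\varepsilon(u_\varepsilon)-\varepsilon|\nabla u_\varepsilon|^2\big)\le R\int_{\partial B_R}e_\varepsilon(g_\xi).
\end{equation}
The integrand on the left is at least $3e_\varepsilon(u_\varepsilon)$, so the energies are bounded.

We now use the theorem of Hutchinson and Tonegawa \cite[Theorem 1]{HT}. For uniformly bounded solutions with bounded energy, it gives the following along a sequence $\varepsilon\to0$.
\begin{itemize}
\item There is a stationary integral varifold $V$ in $B_R$ such that $e_\varepsilon(u_\varepsilon)$ and $\varepsilon|\nabla u_\varepsilon|^2$ both converge locally to $\sigma_0\|V\|$.
\item The functions $u_\varepsilon$ converge almost everywhere to $\pm1$. The multiplicity of $V$ is odd almost everywhere on the reduced boundary of $\{\lim u_\varepsilon=1\}$, and even almost everywhere off it.
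\item The zero sets of $u_\varepsilon$ accumulate in $B_R$ only on $\operatorname{spt}V$.
\end{itemize}
Since the integrand in \eqref{eq:poh} is nonnegative, we can pass to the limit on compact subsets. With \eqref{eq:bdry} this gives $4\|V\|(B_R)\le R^4\max_\xi\cH^3(\Sigma_\xi)$. By \eqref{eq:Sigma} and monotonicity, $D\ge ce^{-\kappa K}$.

In $B_{R/20}$ the density is less than $2$, so there $V$ is the reduced boundary of a $G$-invariant set. Thus $V$ is admissible, and every $\tau_k$ is marked.
\end{proof}

\begin{thm}\label{thm:seq}
There is an absolute constant $C_0$ with the following property. Suppose $\tau_k-\tau_{k-1}\ge C_0k^2$ for all $k\ge2$. Then there is a set $M$ that satisfies (i) and (ii) of Theorem~\ref{thm:main} and is admissible as a varifold, such that
\[
D(\tau)\asymp e^{-\kappa k}\qquad\text{for }\tau\in[\tau_k,\tau_{k+1}],\ k\ge1 .
\]
\end{thm}
\begin{proof}
Fix $K$, and let $V^K$ be given by Proposition~\ref{prop:exist}. There is an absolute integer $m\ge n_0$ such that $J\le K+m$ for $V^K$ at all times.

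\emph{Upper bound for $J$.} We show by downward induction on $k$ that
\begin{equation}\label{eq:up}
J(\tau_k+2)\le k+m+\eta .
\end{equation}
This holds for $k=K$. Assume it for some $k\ge2$, and put $n=k+m-1$. By \eqref{eq:jumpJ} we have $J(\tau_k-2)\le n+1-3\eta$. If $J(\tau_{k-1}+2)>n+\eta$, then Corollary~\ref{cor:time} applies to $[\tau_{k-1}+2,\tau_k-2]$ and gives
\[
C_0k^2-4\le C_1(k+m)^2 .
\]
This is false when $C_0$ is large in terms of $C_1$ and $m$. So \eqref{eq:up} holds for $k-1$.

\emph{Lower bound for $J$.} Since $D\le\pi/2$, the function $J$ has an absolute lower bound. By \eqref{eq:jumpJ} there is therefore an absolute $k_0$ with $J(\tau_{k_0}+2)\ge n_0+1$, provided $K\ge k_0$. We show by induction that
\begin{equation}\label{eq:low}
J(\tau_k+2)\ge k-k_0+n_0+\eta\qquad\text{for }k_0\le k\le K .
\end{equation}
Assume this for some $k<K$, and put $n=k-k_0+n_0$. For $C_0$ large, Corollary~\ref{cor:time} applied to $[\tau_k+2,\tau_{k+1}-2]$ forces $J(\tau_{k+1}-2)>n+1-\eta$. Then \eqref{eq:jumpJ} gives \eqref{eq:low} for $k+1$.

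\emph{The limit.} The bounds \eqref{eq:up} and \eqref{eq:low} do not depend on $K$. A subsequence of $V^K$ converges to an admissible varifold $V$ in $\R^5$. Every $\tau_k$ is marked for $V$, and $D\asymp e^{-\kappa k}$ on $[\tau_k,\tau_{k+1}]$. In particular $D>0$ and $D\to0$. By Lemma~\ref{lem:close}, $V_\tau\to\bC$, which gives (ii) for $M=\operatorname{spt}V$.

\emph{Regularity.} The density of $V$ at a point $p$ is at most $\pi/2$. Equality would make $V$ a cone with vertex $p$, hence equal to $p+\bC$. By symmetry $V$ would then be $\bC$, contrary to $D>0$. So all densities are less than $\pi/2$.

Consider a conical limit boundary of density less than $\pi/2$ that is invariant along a line. By Lemma~\ref{lem:plane}, the link of its cross-section is a smooth embedded minimal surface in $S^3$. Its area is less than $2\pi^2$, so it is a great sphere by the theorem of Marques and Neves \cite[Theorem B]{MN}. By Allard's theorem and Federer's dimension reduction, the singular points of $V$ are isolated. Being isolated, they are fixed by $SO(2)\times SO(2)$, so they lie on the axis. This proves (i).
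\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For large $k$ choose $\tau_k$ with $f(\tau_k)=\kappa k$. Since $(f^3)'\to0$, we have
\begin{equation}\label{eq:gaps}
(\tau_k-\tau_{k-1})/k^2\to\infty .
\end{equation}
So $\tau_k-\tau_{k-1}\ge C_0k^2$ for $k>k_1$, say. Choose $\tau_{k_1-1},\dots,\tau_1$ successively to the left, so that this holds for all $k\ge2$. For large $k$ we have $e^{-f}\asymp e^{-\kappa k}$ on $[\tau_k,\tau_{k+1}]$. Now apply Theorem~\ref{thm:seq}.
\end{proof}

\section{Applications}\label{sec:appl}
\begin{proof}[Proof of Corollary \ref{cor:slow}]
Let $C$ be the constant implicit in Theorem~\ref{thm:seq}. Choose the $\tau_k$ with the spacing required there, and so large that $\varphi\le C^{-1}e^{-\kappa k}$ on $[\tau_k,\infty)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
Let $\tau\in[\tau_k,\tau_{k+1}]$, so that $k\asymp f(\tau)$. Fix a large absolute constant $\Lambda$. By \eqref{eq:gaps}, for large $k$ we have $D\asymp e^{-f(\tau)}$ on $[\tau-2,\tau+\Lambda k^2+2]$. Hence some $\tau'\in[\tau,\tau+\Lambda k^2]$ satisfies
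\[
\delta(\tau')\le C\Lambda^{-1}k^{-2}D(\tau').
\]
If $\Lambda$ and $k$ are large, Proposition~\ref{prop:quant} gives $|v(\tau',0)|\asymp e^{-f(\tau)/2}$. This proves the lower bound.

By \eqref{eq:vtau} and the Cauchy--Schwarz inequality,
\[
|v(\tau,0)-v(\tau',0)|\le C\int_\tau^{\tau'}\delta(u)^{1/2}du\le Cke^{-f(\tau)/2}.
\]
So $|v(\tau,0)|\le Cfe^{-f/2}$. Also $v_t(\tau,0)=0$ and $\delta(\tau)\le Ce^{-f}$. The equation \eqref{eq:ode} and Gronwall's inequality extend the bound to every compact range of $t$. Since $fe^{-f/2}$ is eventually nonincreasing, the upper bound follows.
\end{proof}

\section{Appendix}
\begin{lem}\label{lem:sweep}
For every $K\ge1$ there are $K+1$ functions $v_0,\dots,v_K\in C_c^\infty(-\infty,0)$ such that, for all $\xi\in S^K$, the graph of $v_\xi=\sum\xi_jv_j$ lies in $\{|v|<\pi/8\}$ and has length
\[
\ell\le\pi/4-ce^{-\kappa K}.
\]
\end{lem}
\begin{proof}
Put $\lambda_j=2^{-j}+2^{j-K}$ for $0\le j\le K$, so that $\sum\lambda_j\le4$. Let $t_0=-T$ and $t_{j+1}=t_j-\pi/\beta-\lambda_j$. Approximating the first Dirichlet eigenfunction, choose $\chi_j\in C_c^\infty(t_{j+1},t_j)$ with
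\[
|\chi_j|+|\chi_j'|\le C,\qquad\int(\chi_j'^2-\beta^2\chi_j^2)\le-c\lambda_j .
\]
Set $v_j=\mu\lambda_j^{1/2}e^{-3(t-t_j)/2}\chi_j$, where $\mu>0$ is small. We have $s^3=8e^{3t}(1+O(e^{2t}))$ and
\[
\int e^{3t}(v_j'^2-4v_j^2)=\mu^2\lambda_je^{3t_j}\int(\chi_j'^2-\beta^2\chi_j^2).
\]
So adding $\xi_jv_j$ changes \eqref{eq:len} by at most
\[
\xi_j^2\mu^2\lambda_je^{3t_j}\big(-c\lambda_j+C\mu^2\lambda_j+Ce^{2t_j}\big).
\]
Since $\pi/\beta>2$, we have $e^{2t_j}\le e^{-2T}\lambda_j$. Fix $\mu$ small and $T$ large, independently of $K$. The change is then at most $-c\,\xi_j^2\lambda_j^2e^{3t_j}$. Finally, $e^\kappa>4$ gives
\[
\lambda_j^2e^{3t_j}\ge c\,4^{j-K}e^{-\kappa j}\ge ce^{-\kappa K}.
\]
The supports are disjoint, so these changes add up.
\end{proof}

The next lemma is a standard form of the Borsuk--Ulam theorem.

\begin{lem}\label{lem:BU}
Let $\mathcal E$ be a Banach space with a bounded linear involution $\iota$. Let $\mathcal T:\mathcal E\times S^K\to\mathcal E$ be continuous with relatively compact range, and suppose $\mathcal T(\iota u,-\xi)=\iota\mathcal T(u,\xi)$. Let $\Phi:\mathcal E\to\R^K$ be continuous with $\Phi\circ\iota=-\Phi$. Then there is a pair $(u,\xi)$ with $u=\mathcal T(u,\xi)$ and $\Phi(u)=0$.
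\end{lem}
\begin{proof}
Suppose not. By compactness, $\Phi$ is also nonzero at the fixed points of every sufficiently good uniform approximation of $\mathcal T$. Choose an equivariant approximation $\mathcal T'$ with bounded range in a finite-dimensional invariant subspace $\mathcal E'$. The involution $(u,\xi)\mapsto(\iota u,-\xi)$ is free. So we may assume that $u-\mathcal T'(u,\xi)$ is smooth on $\mathcal E'\times S^K$ and transverse to $0$.

Its zero set $Z$ is a closed $K$-manifold with a free involution. For each $\xi$ the map $u\mapsto u-\mathcal T'(u,\xi)$ has degree one. Hence the projection $Z/\mathbb Z_2\to\R P^K$ has odd degree. The class $z\in H^1(Z/\mathbb Z_2;\mathbb Z_2)$ of the double cover therefore satisfies $z^K\ne0$. But $\Phi/|\Phi|$ is an equivariant map $Z\to S^{K-1}$, which gives $z^K=0$.
\end{proof}

\end{document}
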